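# Deterministic Approximate Counting from Spectral Independence

Claude

*Autonomous unpublished manuscript*

## Abstract

A distribution is spectrally independent if its pairwise influence matrices have bounded largest eigenvalue under every conditioning. This property is known to give randomized approximate counting. We prove that it also gives deterministic approximate counting. For permissive, totally connected, spectrally independent spin systems on bounded-degree graphs, the partition function can be approximated to relative error $\varepsilon$ in deterministic time $\exp(O(\log^9(n/\varepsilon)))$. No spatial mixing, zero-freeness or coupling assumption is needed.

We obtain deterministic quasi-polynomial algorithms for the hardcore model on spectral expanders far beyond the uniqueness threshold, and for edge colorings with $(2+o(1))\Delta$ colors. The same method handles every Ising model, dense or sparse, whose interaction matrix has spectral width bounded below one.

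## 1 Introduction

Let $G=(V,E)$ be a graph with $n$ vertices and maximum degree at most $\Delta$. A spin system on $G$ gives each configuration $\sigma\in[q]^V$ the weight
$$w(\sigma)=\prod_{v\in V}w_v(\sigma_v)\prod_{uv\in E}w_{uv}(\sigma_u,\sigma_v).$$
Its partition function is $Z=\sum_\sigma w(\sigma)$, and its Gibbs distribution is $\mu=w/Z$. We need two definitions.

**Definition 1.1 (Permissive System).** The system is *$b$-permissive* if all factors take values in $\{0\}\cup[b,1]$, and for every vertex $v$ and every assignment to its neighbors, some spin at $v$ makes all factors involving $v$ positive.

A *pinning* $\tau$ is an assignment to a set of vertices such that all factors inside the set are positive. In a permissive system every pinning extends greedily to a configuration of positive weight, so the conditional distribution $\mu^\tau$ is defined. A spin is *available* at an unpinned vertex if adding it to $\tau$ gives a pinning. The system is *totally connected* if the Glauber dynamics for every $\mu^\tau$ is irreducible. Soft interactions, the hardcore model, and colorings with $q\ge\Delta+2$ are all permissive and totally connected.

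**Definition 1.2 (Spectral Independence; [ALO20, CGSV21]).** Let $\Psi^\tau$ be the matrix indexed by pairs of an unpinned vertex and an available spin, with entries
$$\Psi^\tau\big((u,a),(v,c)\big)=\mu^\tau(\sigma_v=c\mid\sigma_u=a)-\mu^\tau(\sigma_v=c)$$
for $u\ne v$, and zero for $u=v$. The system is *$\eta$-spectrally independent* if $\lambda_{\max}(\Psi^\tau)\le\eta$ for every pinning $\tau$.

Anari, Liu and Oveis Gharan [ALO20] introduced this notion and showed that it implies rapid mixing, and hence a randomized approximation of $Z$. Deterministic algorithms have needed stronger hypotheses. In particular, the general result of [CFGZZ25] assumes coupling independence, and leaves open whether the eigenvalue bound alone suffices. We show that it does, in quasi-polynomial time.

**Theorem 1.3 (Main).** For all $\Delta,q,b,\eta$ there are a constant $C$ and a deterministic algorithm with the following guarantee. Given $\varepsilon\in(0,1/2)$ and a $b$-permissive, totally connected, $\eta$-spectrally independent system of maximum degree at most $\Delta$, it outputs $\widehat Z\in[e^{-\varepsilon}Z,e^\varepsilon Z]$ in time
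$$\exp\big(C\log^9(n/\varepsilon)\big).$$

Running times omit a factor polynomial in the bit length of the input. To our knowledge, no deterministic algorithm running in time $\exp(n^{o(1)})$ was known under these hypotheses. We do not obtain polynomial time.

### 1.1 Connections to Gaussian Integration

We compute marginals by writing them as nested Gaussian integrals. Throughout, $g$ is a standard Gaussian vector. A random vector is *$k$-wise Gaussian* if any $k$ of its coordinates are independent standard Gaussians. For a smooth map $X$ between Euclidean spaces, put
$$\|D^rX\|=\sup_\omega\ \sup_{|u|=1}\big\|\nabla^r\langle u,X\rangle(\omega)\big\|_{\rm HS},$$
where the Hilbert–Schmidt norm of a tensor is the Euclidean norm of its entries.

Fix constants $B,M\ge1$. The accuracy parameter $k$ is always an even integer, at least $10\log_2n$ and larger than a constant depending on $B,M$.

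**Definition 1.4 (Ladder).** A *ladder* consists of coordinate subspaces $\mathbb R^n=E_0\supseteq\dots\supseteq E_M$, smooth functions $F_i:E_i\to\mathbb R$, and known linear maps $A_i:\mathbb R^n\to E_i$, with
$$F_{i+1}(y)=\log\mathbb E\exp F_i(y+A_ig)\qquad(y\in E_{i+1}).$$
The gradients $f_i=\nabla F_i$ must satisfy the following, for some functions $\beta_i:E_i\to[0,\infty)$ and known numbers $\rho_i\ge\sup_x\|A_i^\top f_i(x)\|_\infty$.

* **(L1)** $\|f_i\|_\infty\le B$, $\|Df_i\|\le B$, $\|A_i\|^2\le1/(4B)$, and $\|D^rf_i\|\le(Bk)^rr!$ for $r\ge2$.
* **(L2)** For every $y\in E_{i+1}$ and every $k$-wise Gaussian $\xi$,
$$\mathbb E\sup_{\|d\|_\infty\le\rho_i}\beta_i\big(y+A_i(\xi+d)\big)\le\beta_{i+1}(y).$$
* **(L3)** If $\beta_0(c)<1$, then on the cube $\|x-c\|_\infty\le1/B$ each coordinate of $f_0$ is within $2^{-k}$ of a function of at most $k$ coordinates. A fixed algorithm, given only $x$ and running in time $\exp(O(k^2))$, computes each coordinate to within $2^{-k}$ on all such cubes.

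Informally, the bottom function is local at typical points, and $\beta_i$ bounds the chance of descending to an atypical one. We prove two theorems about ladders.

**Theorem 1.5.** For any ladder and $y\in E_M$, the vector $f_M(y)$ can be computed deterministically in time $\exp(O(k^9))$, with Euclidean error $O(n^2k^6)(2^{-k}+\beta_M(y))$.

**Theorem 1.6.** Take a system as in Theorem 1.3, a vertex $v$, and distinct spins $c,c'$ available at $v$. One can construct two ladders with $\beta_M(0)\le n2^{-k}$ whose values of $\partial_vF_M(0)$ differ by
$$\gamma\big(\mu(\sigma_v=c')-\mu(\sigma_v=c)\big),$$
for an explicit $\gamma\ge1/4$. The constants $B,M$ depend only on $\Delta,q,b,\eta$.

*Proof of Theorem 1.3.* Take $k=O(\log(n/\varepsilon))$. The two theorems give all differences of marginals at $v$, and so the marginals themselves, to within $\varepsilon/(10qn)$. Pin $v$ to the spin with the largest estimate, whose true marginal is at least $1/(2q)$. Delete $v$, absorb its edge factors into its neighbors, and repeat.

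Every system obtained satisfies the hypotheses with $b^{\Delta+1}$ in place of $b$. We end with a configuration $\sigma$ and an $e^{\pm\varepsilon}$-approximation of $\mu(\sigma)$. Finally, $Z=w(\sigma)/\mu(\sigma)$. ∎

Spectral independence enters only through the Poincaré inequality that its local-to-global theory provides (Theorem 2.2). Hence Theorem 1.3 also holds if one assumes instead that the Glauber dynamics has optimal spectral gap under every pinning.

### 1.2 Applications to Deterministic Counting

**Corollary 1.7.** For fixed $\Delta,q,\lambda$ and $\alpha>0$, the following have deterministic approximation schemes running in time $\exp(O(\log^9(n/\varepsilon)))$ on graphs of maximum degree $\Delta$.

1. The hardcore partition function at fugacity $\lambda$, when $\lambda|\lambda_{\min}|\le1-\alpha$, where $\lambda_{\min}$ is the least adjacency eigenvalue.
2. The number of proper edge $q$-colorings, when $q\ge(2+\alpha)\Delta$ and $\Delta\ge\Delta_0(\alpha)$.

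*Proof.* Under the first condition the Glauber dynamics has spectral gap $\Omega_\alpha(1/n)$ [CCCYZ25, GJMPPS26]. By interlacing, the condition passes to induced subgraphs, and so to all pinnings. Under the second condition, [WZZ24] proves spectral independence under all pinnings for colorings of the line graph. ∎

When $|\lambda_{\min}|=O(\sqrt\Delta)$, as in random regular graphs, the first item reaches $\lambda=\Theta(\Delta^{-1/2})$. Weitz's algorithm [Wei06] stops at the uniqueness threshold, which is about $e/\Delta$. For edge colorings, the deterministic algorithm of [CWZZ25] needs $3\Delta$ colors.

Ladders also apply without a degree bound. Let $\mu_{J,h}(\sigma)\propto\exp(\frac12\sigma^\top J\sigma+\langle h,\sigma\rangle)$ on $\{\pm1\}^n$, with $J$ symmetric.

**Theorem 1.8.** Suppose $\|J\|\le K$ and $\operatorname{Cov}(\mu_{sJ,y})\preceq\eta I$ for all $s\in[0,1]$ and $y\in\mathbb R^n$. Then for every $h$, the partition function of $\mu_{J,h}$ has a deterministic approximation scheme running in time $\exp(O_{K,\eta}(\log^9(n/\varepsilon)))$.

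*Proof.* Replace $J$ by $J+KI\succeq0$, which changes none of the distributions. Set
$$F_i(y)=\log\sum_\sigma\exp\Big(\tfrac{i}{2M}\sigma^\top J\sigma+\langle y,\sigma\rangle\Big),\qquad A_i=(J/M)^{1/2},\qquad\beta_i=0.$$
The Hessian of $F_i$ is a covariance matrix of norm at most $\eta$. Also $\log\mathbb E\exp F_i(y+\sqrt{t_0}g)=F_i(y)+nt_0/2$, so Lemma 2.3 with $t_0=1/(2\eta)$ bounds the higher derivatives. Thus (L1) holds for suitable constants $B,M$. Condition (L2) is trivial, and (L3) holds because $\partial_vF_0(y)=\tanh y_v$.

Theorem 1.5 now computes the mean $f_M(h)$ of $\mu_{J,h}$. The hypothesis survives pinning, by sending fields to infinity, so we finish as in Theorem 1.3. ∎

The hypothesis holds, after a diagonal shift, whenever $\lambda_{\max}(J)-\lambda_{\min}(J)\le1-\alpha$ [BB19, EKZ22]. For any fixed width greater than one, approximation is NP-hard [GKK24].

### 1.3 Related Works

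The main deterministic techniques are correlation decay [Wei06], polynomial interpolation [Bar16, PR17], linear programming [Moi19], and derandomized local simulation of Markov chains [FGWWY23]. The closest result to ours is that of Chen, Feng, Guo, Zhang and Zou [CFGZZ25]. They give an FPTAS for bounded-degree systems with coupling independence, and where it applies their algorithm is faster than ours. For random dense interactions, [BHLLR25] obtains deterministic quasi-polynomial algorithms through zero-freeness. Theorem 1.8 is a worst-case statement and allows arbitrary fields.

Several of our tools come from earlier work.

* Splitting a measure into log-concave Gaussian layers follows [BB19] and stochastic localization [CE22]. Nested estimation of the resulting gradients appears in the randomized algorithm of [HZDMZ24].
* The pseudorandom generator is Kane's [Kan11]. Analyzing it one summand at a time is standard for polynomial threshold functions [OST20, KM22].
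* Certifying an approximation by a low-degree error polynomial is in the spirit of [Bra10].
* Section 3 uses the finite-speed argument of [BKMP05] and the Bochner method of [BCDP06]. A related small-Hessian criterion is in [AJKPV24].
* The contraction of Hamiltonian Monte Carlo is as in [MS21].

The new steps are the smooth encoding of pinnings in Section 4, and the commutation argument in Section 5, which lets the generator fool a long adaptive computation.

### 1.4 Relation to Existing Notions of Independence

Coupling independence bounds the expected number of disagreements caused by changing one spin, which is an $\ell_1$ condition. Spectral independence is an $\ell_2$ condition, and it is strictly weaker.

For example, take the Ising model on a complete $\Delta$-ary tree at inverse temperature $0.1/\sqrt\Delta$. It satisfies the spectral condition above. Yet for large $\Delta$ the total influence of the root grows polynomially in $n$. Exploring only the neighborhood of a disagreement therefore gives no useful bound in this regime.

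### 1.5 Proof Overview

We attach a Gaussian variable to each vertex, and the interval containing it determines the spin to which the vertex is pinned. To make this rule smooth, the pinning must soften to an external field near the ends of the intervals. Spectral independence says nothing about general fields, but we show that it survives arbitrary fields on a well-separated set. We keep the soft vertices separated by leaving later vertices near them unpinned. The resulting log-partition functions have bounded Hessians everywhere. At typical points almost all vertices are pinned, so the system breaks into small components.

Each rung of the ladder is a strongly log-concave integral, which Hamiltonian Monte Carlo computes. Under a small perturbation of its noise, the whole trajectory is close to a low-degree polynomial. This polynomial nearly solves the equations of motion, and locality shows that it still does so when the perturbation has only limited independence. The equations are contracting, so a near-solution is close to the true one. Limited independence therefore gives almost the correct expectation.

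### 1.6 Structure of the Paper

Section 2 collects background. Section 3 treats separated fields. Sections 4 and 5 prove Theorems 1.6 and 1.5. Appendix A proves a smoothing lemma.

## 2 Preliminaries

We write $|\cdot|$ for the Euclidean norm. The letter $C$ denotes constants that may change between lines and do not depend on $n$ or $k$.

### 2.1 Spin Systems

Let $Z(\tau)$ be the total weight of the configurations extending $\tau$.

**Fact 2.1.** Suppose changing the spin of a pinned vertex $v$ turns the pinning $\tau$ into a pinning $\tau'$. Then $Z(\tau')/Z(\tau)=\mathbb E_{\mu^\tau}h$, where $h$ depends only on spins within distance two of $v$, and $1/C\le h\le C$ with $C=C(\Delta,q,b)$. For two such changes at distance greater than four, the ratio is the expectation of the product of the two functions.

*Proof.* Fix the spins outside the closed neighborhood of $v$. Sum, over the spins of the unpinned neighbors, the product of all factors involving $v$ or one of these neighbors. For either spin at $v$, permissiveness puts this sum in $[b^{(\Delta+1)^2},q^\Delta]$. Let $h$ be the ratio of the two sums. For distant vertices these summations are independent. ∎

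In particular, every available spin has conditional probability bounded below by a constant. The local-to-global theory of spectral independence then gives the following.

**Theorem 2.2 ([CLV21, BCCPSV22]).** For a system as in Theorem 1.3, there is $C_P=C_P(\Delta,q,b,\eta)$ such that for every pinning $\tau$ and function $f$,
$$\operatorname{Var}_{\mu^\tau}(f)\le C_P\sum_v\mathbb E_{\mu^\tau}\operatorname{Var}(f\mid\sigma_{V\setminus v}).$$

### 2.2 Gaussian Analysis

Let $Y^{=j}$ be the degree-$j$ Hermite component of $Y(g)$. We use the standard facts [OD14]
$$\sum_{j\ge r}\frac{j!}{(j-r)!}\|Y^{=j}\|_2^2=\mathbb E\|\nabla^rY\|_{\rm HS}^2,\qquad\|Y^{=r}\|_p\le(p-1)^{r/2}\|Y^{=r}\|_2\quad(p\ge2).\tag{1}$$
A polynomial of degree at most $K$ has the same expectation under all $K$-wise Gaussian vectors.

An $\alpha$-strongly log-concave measure satisfies $\operatorname{Var}f\le\alpha^{-1}\mathbb E|\nabla f|^2$. Under it, a $1$-Lipschitz function deviates from its mean by more than $s$ with probability at most $2e^{-\alpha s^2/2}$.

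**Lemma 2.3 (Smoothing).** Let $\Phi$ be smooth with bounded gradient and $\|\nabla^2\Phi\|\le B_0$, where $B_0\ge1$. For $t_0\le1/(2B_0)$ define the *$t_0$-smoothing* $F(y)=\log\mathbb E\exp\Phi(y+\sqrt{t_0}g)$, and let $\pi_y(x)\propto\exp(\Phi(x)-|x-y|^2/2t_0)$. Then $\pi_y$ is $1/(2t_0)$-strongly log-concave with mean $y+t_0\nabla F(y)$, and
$$\nabla F(y)=\mathbb E_{\pi_y}\nabla\Phi,\qquad\|\nabla^2F\|\le2B_0,\qquad\|D^r\nabla F\|\le(2/t_0)^rr!\quad(r\ge2).$$

## 3 Spectral Independence under Separated Fields

In this section, constants depend only on $\Delta,q,b,\eta$. A vertex set is *$R$-separated* if its pairwise distances exceed $R$.

**Proposition 3.1.** There are constants $R\ge4$ and $C$ such that the following holds. Let $\tau$ be a pinning, $S$ an $R$-separated set of unpinned vertices, and $\nu$ the marginal of $\mu^\tau$ on $S$. For $v\in S$ let $\ell_v$ be any probability vector on the available spins, and let $\pi(\sigma)\propto\nu(\sigma)\prod_v\ell_v(\sigma_v)$. Then for all functions $\phi_v$,
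$$\operatorname{Var}_\pi\Big(\sum_{v\in S}\phi_v(\sigma_v)\Big)\le C\sum_{v\in S}\sum_c\ell_v(c)\phi_v(c)^2.$$

The support of $\nu$ is the product of the lists of available spins. A *move* $\alpha=(v,c)$ resets $v\in S$ to an available spin $c$, and we write $\sigma^\alpha$ for the result. By Fact 2.1,
$$1/C\le\nu(\sigma^\alpha)/\nu(\sigma)\le C.\tag{2}$$
For moves at different vertices define
$$Q_\sigma(\alpha,\alpha')=\frac{\nu(\sigma^{\alpha\alpha'})\nu(\sigma)}{\nu(\sigma^\alpha)\nu(\sigma^{\alpha'})}-1,$$
and set the entry to zero for moves at the same vertex. This is a pairwise influence matrix that external fields do not change.

**Claim 3.2.** As $R\to\infty$, $\|Q_\sigma\|\to0$ uniformly in the system, $\tau$, $S$ and $\sigma$.

*Proof of Proposition 3.1.* Consider the chain that makes the move $\alpha=(v,c)$ at rate
$$r_\alpha(\sigma)=\ell_v(c)\sqrt{\nu(\sigma^\alpha)/\nu(\sigma)}.$$
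It is reversible for $\pi$ and irreducible on its support. Write $\nabla_\alpha f=f(\sigma^\alpha)-f(\sigma)$. Let $\mathcal L=\sum_v\mathcal L_v$ be the generator and $\mathcal E(f)=\frac12\mathbb E_\pi\sum_\alpha r_\alpha(\nabla_\alpha f)^2$ the Dirichlet form.

By (2), both the rates at $v$ and the conditional law of $\sigma_v$ are within constant factors of $\ell_v$. So each single-site chain has gap at least a constant $c_0>0$, and $\sum_v\mathbb E(\mathcal L_vf)^2\ge c_0\mathcal E(f)$.

Two moves at different vertices span a square of configurations, which we label $00,10,01,11$. The quantity $\pi(\sigma)r_\alpha r_{\alpha'}(1+Q_\sigma(\alpha,\alpha'))^{1/4}$ is the same at all four corners, since it equals a fixed factor times $(\nu_{00}\nu_{10}\nu_{01}\nu_{11})^{1/4}$. The sum of $\nabla_\alpha f\,\nabla_{\alpha'}f$ over the corners is $(f_{00}-f_{10}-f_{01}+f_{11})^2\ge0$. Subtracting these nonnegative terms gives
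$$\mathbb E(\mathcal Lf)^2\ge c_0\mathcal E(f)-\mathbb E\sum_{\alpha,\alpha'}\big((1+Q_\sigma(\alpha,\alpha'))^{1/4}-1\big)\,r_\alpha\nabla_\alpha f\;r_{\alpha'}\nabla_{\alpha'}f.$$

The operator norm is submultiplicative under entrywise products. Expanding the fourth root, the matrix in this sum has norm at most $\|Q_\sigma\|$ once $\|Q_\sigma\|\le1/2$. The rates are bounded, so Claim 3.2 gives $\mathbb E(\mathcal Lf)^2\ge\frac{c_0}2\mathcal E(f)$ for large $R$. Applying this to eigenfunctions shows that the spectral gap is at least $c_0/2$. The proposition is the resulting Poincaré inequality for $f=\sum_v\phi_v$, combined with (2). ∎

*Proof of Claim 3.2.* Work in $L^2(\mu^{\tau\cup\sigma})$. By Fact 2.1, the entries for distinct vertices are $\operatorname{Cov}(h_\alpha/\mathbb Eh_\alpha,\,h_{\alpha'}/\mathbb Eh_{\alpha'})$. Given a vector $x=(x_v)_{v\in S}$, put $f_v=\sum_cx_{v,c}(h_{v,c}/\mathbb Eh_{v,c}-1)$ and $f=\sum_vf_v$. Then
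$$x^\top Q_\sigma x=\sum_{u\ne v}\langle f_u,f_v\rangle,\qquad\|f_v\|_\infty\le C|x_v|.$$
The $f_v$ depend on disjoint balls of radius two, so Theorem 2.2 gives $\|f\|_2^2\le C|x|^2$. Let $P_t$ be the Glauber semigroup with rate one at each vertex. The same theorem gives
$$\Big|\sum_{u\ne v}\langle f_u,P_tf_v\rangle\Big|=\Big|\langle f,P_tf\rangle-\sum_v\langle f_v,P_tf_v\rangle\Big|\le Ce^{-t/C_P}|x|^2.$$

Now suppress all updates in the ball around $u$. The modified chain preserves both the measure and $f_u$, so its correlation between $f_u$ and $f_v$ stays equal to $\langle f_u,f_v\rangle$. Couple it with the original chain using the same clocks and update variables. If $u,v$ are at distance $r$, a disagreement can reach the ball around $v$ only if $r-4$ clocks along some path ring in order. Hence
$$|\langle f_u,P_tf_v\rangle-\langle f_u,f_v\rangle|\le C|x_u||x_v|\frac{(\Delta t)^{r-4}}{(r-4)!}.$$
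Bounding this error matrix by its row sums yields
$$\|Q_\sigma\|\le Ce^{-t/C_P}+C\sum_{r>R}\Delta^r\frac{(\Delta t)^{r-4}}{(r-4)!}.$$
Choose $t$ large, and then $R$ large. ∎

## 4 Encoding Pinnings by Gaussians

This section proves Theorem 1.6. Fix $R$ from Proposition 3.1. Greedily partition $V$ into a constant number of $R$-separated classes $V_1,\dots,V_\chi$, with the vertex of interest in $V_1$. A vertex is *earlier* than another if its class has smaller index.

We will choose a small constant $\delta$ with $\delta':=(\chi+3)\delta<1/2$. Put $t_0=\delta^2/(50k)$.

### 4.1 The Encoding

The points $1,\dots,q-1$ cut $\mathbb R$ into $q$ intervals. Let $\theta(x)$ be the distance from $x$ to this set of points. Fix two families of explicit smooth functions.

* A partition of unity $\varphi_1,\dots,\varphi_q\ge0$, obtained by convolving the indicators of the intervals with a bump supported on $[-\delta,\delta]$. Then $|\varphi_a'|=O(1/\delta)$.
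* Cutoffs $\zeta_j$ equal to $0$ where $\theta\le j\delta$, equal to $1$ where $\theta\ge(j+1)\delta$, and strictly between otherwise. All derivatives of $\zeta_j$ vanish where it equals $0$ or $1$.

For $\omega\in\mathbb R^V$ and $v\in V_j$, let
$$a_v(\omega)=\prod_{u\text{ earlier than }v,\ \operatorname{dist}(u,v)\le jR}\zeta_j(\omega_u).$$
Call $v$ *free* if $a_v=0$, *fixed* if $a_v=1$ and $\theta(\omega_v)\ge\delta$, and *soft* otherwise.

**Fact 4.1.** If $a_v>0$, then every earlier vertex within distance $R$ of $v$ is fixed.

*Proof.* Let $v\in V_j$, and let $u\in V_i$ be such a vertex. Every vertex appearing in $a_u$, and $u$ itself, appears in $a_v$. All of them therefore have $\theta>j\delta\ge(i+1)\delta$. ∎

We now define likelihoods $\ell_v(c;\omega)$, class by class. If $v$ is free, set $\ell_v\equiv1$. Otherwise its earlier neighbors are fixed, and by induction each has been given a spin. Let $L_v$ be the list of spins available at $v$ given theirs. Choose a surjection $[q]\to L_v$ by a rule depending only on $v$ and $L_v$.

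For $c\in L_v$, let $p_c$ be the sum of the $\varphi_a$ over the preimage of $c$, normalized to have mean one under $N(0,1+t_0)$. Put $p_c=0$ for $c\notin L_v$, and set
$$\ell_v(c;\omega)=1-a_v(\omega)+a_v(\omega)\,p_c(\omega_v).$$
If $v$ is fixed, then $\ell_v$ is supported on one spin, and we give $v$ that spin.

The list $L_v$ is locally constant on $\{a_v>0\}$, and $a_v$ vanishes to all orders elsewhere. Hence $\ell_v$ is smooth, with first and second derivatives bounded by constants. It depends only on coordinates within distance $\chi R$ of $v$. The functions $p_c$ are bounded independently of $\delta$, and $\sum_cp_c\ge1$.

For $s\in[0,1]$, let $\ell_v^s$ be $\ell_v$ with each $p_c$ convolved with $N(0,s)$. On $\mathbb R^{V_{\le j}}$ define
$$\Phi_{j,s}(\omega)=\log\sum_\sigma w(\sigma)\prod_{v\in V_{<j}}\ell_v(\sigma_v;\omega)\prod_{v\in V_j}\ell_v^s(\sigma_v;\omega).$$
Terms with $a_v>0$ and $\sigma_v\notin L_v$ vanish. So the normalization of $p_c$ gives
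$$\mathbb E_{\omega_{V_j}\sim N(0,(1+t_0)I)}\,e^{\Phi_{j,0}(\omega)}=e^{\Phi_{j-1,0}(\omega)},\qquad e^{\Phi_{0,0}}=Z.\tag{3}$$

Three lemmas describe this encoding.

**Lemma 4.2 (Derivatives).** There is a constant $B_0\ge1$, depending on $\delta$, with $\|\nabla\Phi_{j,s}\|_\infty\le B_0$ and $\|\nabla^2\Phi_{j,s}\|\le B_0$ everywhere. There is a constant $C_0$, independent of $\delta$, with
$$|\partial_v\Phi_{j,s}|\le C_0\min(\delta^{-1},s^{-1/2})\qquad(v\in V_j).$$

Let $G'$ join the vertices at distance at most $2\chi R+1$ in $G$. Call $u$ *marked* at $c\in\mathbb R^V$ if $\theta(c_u)\le\delta'$.

**Lemma 4.3 (Locality).** Let $F_0$ be the $t_0$-smoothing of $\Phi_{\chi,0}$. Let $\beta_0(c)$ count the $G'$-connected sets of $k$ marked vertices. Then (L3) holds for any $B\ge1/\delta$.

Let $t\le\delta^2$ be a power of $1/4$, and put $m=1/t$. Define
$$\bar\rho_l=C_0\sqrt t\,\min\big(\delta^{-1},(lt)^{-1/2}\big),\qquad\psi_0(x)=\mathbf 1[\theta(x)\le\delta'],$$
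$$\psi_{l+1}(x)=\mathbb E\sup_{|d|\le\bar\rho_l}\psi_l\big(x+\sqrt t(g+d)\big).$$

**Lemma 4.4 (Escape).** As $\delta\to0$, $\psi_m(0)\to0$ uniformly in $t\le\delta^2$.

*Proof of Theorem 1.6.* Let $\Delta'$ be a constant bounding the degrees of $G'$. Choose $\delta$ so that $\psi_m(0)\le1/(2e\Delta')$. Next take $B=\max(2B_0,100/\delta^2)$, and finally a constant $t\le1/(4B)$.

Index the rungs by pairs $(j,l)$, with $j$ running from $\chi$ down to $1$ and $l$ from $0$ up to $m$. Let $F_{(j,l)}$ be the $t_0$-smoothing of $\Phi_{j,lt}$. Let $A_{(j,l)}$ be $\sqrt t$ times the projection onto $\mathbb R^{V_j}$. By (3), the restriction of $F_{(j,m)}$ to $\mathbb R^{V_{<j}}$ is $F_{(j-1,0)}$. For $j>1$ we make this restriction and identify the two rungs. This gives the ladder recursion with $M=\chi m$.

Lemmas 2.3 and 4.2 give (L1) and allow $\rho_{(j,l)}=\bar\rho_l$. Lemma 4.3 gives (L3). For (L2), set
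$$\beta_{(j,l)}(y)=\sum_T\ \prod_{u\in T\cap V_{<j}}\psi_0(y_u)\prod_{u\in T\cap V_j}\psi_l(y_u)\prod_{u\in T\cap V_{>j}}\psi_m(0),$$
where $T$ ranges over the $G'$-connected sets of size $k$. Move the supremum in (L2) onto the individual factors. The coordinates of $\xi$ in $T$ are independent, so (L2) follows from the definition of $\psi_{l+1}$. There are at most $n(e\Delta')^k$ sets $T$, so $\beta_M(0)\le n2^{-k}$.

For $v\in V_1$ we have
$$\partial_vF_M(0)=\sum_a\mu(\sigma_v=a)\gamma_a,\qquad\gamma_a=\frac{\mathbb E[xp_a(x)]}{1+t_0},\quad x\sim N(0,1+t_0).$$
Choose the surjection at $v$ so that only the first interval maps to $c$. Then $p_c$ is nonincreasing, so $\gamma_c\le0$. The function $p_{c'}$ is supported on $[1/2,\infty)$, so $\gamma_{c'}\ge1/4$. The second ladder exchanges the preimages of $c$ and $c'$. The theorem follows with $\gamma=\gamma_{c'}-\gamma_c$. ∎

### 4.2 Bounding the Hessian: Proof of Lemma 4.2

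Fix $\omega$. The spins of the fixed vertices in $V_{<j}$ form a pinning $\tau$. Let $S$ consist of the soft vertices in $V_{<j}$ and the vertices of $V_j$ with $a_v>0$. By Fact 4.1, $S$ is $R$-separated, and the pinned neighbors of any $v\in S$ are exactly its earlier neighbors. So $L_v$ is its list of available spins under $\tau$.

The likelihoods outside $S$ have vanishing derivatives at $\omega$. To second order at $\omega$, then, $\Phi_{j,s}$ equals a constant plus
$$\log\sum_{\sigma_S}\nu(\sigma_S)\prod_{v\in S}\ell_v(\sigma_v),$$
where $\nu$ is the marginal of $\mu^\tau$ on $S$ and we drop the superscript $s$. We have $1\le\sum_{c\in L_v}\ell_v(c)\le C$. In particular the sum is positive, and Proposition 3.1 applies after normalizing each $\ell_v$.

Let primes denote derivatives in a direction $u$. Let $|u|_v$ be the norm of $u$ on the ball of radius $\chi R$ around $v$, so that $\sum_v|u|_v^2\le C|u|^2$. Everywhere $\ell_v\ge0$ and $|\ell_v''|\le C|u|_v^2$. Taylor's theorem then gives $(\ell_v')^2\le C\ell_v|u|_v^2$.

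Put $\phi_v=\ell_v'/\ell_v$, with value zero where $\ell_v=0$. Differentiating twice gives
$$\Phi_{j,s}''=\operatorname{Var}_\pi\Big(\sum_v\phi_v\Big)-\sum_v\mathbb E_\pi\phi_v^2+\sum_v\mathbb E_\pi\frac{\sum_c\nu(c\mid\sigma_{S\setminus v})\,\ell_v''(c)}{\sum_c\nu(c\mid\sigma_{S\setminus v})\,\ell_v(c)}.$$
By Proposition 3.1 and (2), each of the three terms is $O(|u|^2)$.

Similarly, $|\Phi_{j,s}'|\le C\sum_{v\in S}\max_c|\ell_v'(c)|$, with $C$ independent of $\delta$. Each coordinate affects boundedly many likelihoods, which gives the gradient bound. A coordinate $v\in V_j$ affects only $\ell_v^s$. Since $p_c$ is bounded and $O(1/\delta)$-Lipschitz, its convolution with $N(0,s)$ has derivative $O(\min(\delta^{-1},s^{-1/2}))$. ∎

### 4.3 Small Components: Proof of Lemma 4.3

Write $\Phi=\Phi_{\chi,0}$. Suppose $\beta_0(c)<1$, so every $G'$-component of marked vertices has size less than $k$.

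On the cube $\mathcal C=\{x:\|x-c\|_\infty\le2\delta\}$, an unmarked coordinate stays in one interval and has $\theta>(\chi+1)\delta$. No likelihood depends on it there. A vertex farther than $\chi R$ from all marked vertices is fixed, with constant likelihood. The $\chi R$-neighborhoods of distinct components are disjoint and nonadjacent. Hence on $\mathcal C$, the function $\Phi$ is a constant plus a sum of terms, each depending only on the coordinates of one component.

Let $\|y-c\|_\infty\le\delta$. The mean of $\pi_y$ is within $t_0B_0\le\delta/2$ of $y$ in each coordinate. Concentration gives
$$\pi_y(\|x-y\|_\infty>\delta)\le2ne^{-\delta^2/(16t_0)}\le8^{-k}.$$
So conditioning on $x\in\mathcal C$ changes $\partial_vF_0(y)=\mathbb E_{\pi_y}\partial_v\Phi$ by at most $2^{-k-1}$. The conditioned measure is a product over the components and the unmarked coordinates. The conditional expectation therefore depends only on the coordinates of $y$ in the component of $v$, and is zero if $v$ is unmarked.

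The algorithm knows only $y$. It marks the vertices with $\theta(y_u)\le(\chi+2)\delta$, all of which are marked at $c$. The same factorization holds on the cube $\|x-y\|_\infty\le\delta$. Each term of $\Phi$ and its gradient can be evaluated by enumerating $q^{O(k)}$ configurations.

The conditional expectation is then a ratio of integrals in fewer than $k$ dimensions. Both $\partial_v\Phi$ and the log-density are $k^{O(1)}$-Lipschitz. A grid of mesh $2^{-O(k)}$ suffices, and takes time $\exp(O(k^2))$. If some component is too large, the algorithm returns zero. ∎

### 4.4 Escaping the Thresholds: Proof of Lemma 4.4

Let $U=24C_0+300$ and $W(u)=\min(1,U/|u|)$. There is $\lambda=\lambda(C_0)<1$ such that
$$\mathbb E\sup_{|d|\le3C_0}W\Big(2\big(u+\tfrac{\sqrt3}2g+d\big)\Big)\le\lambda W(u)\qquad(u\in\mathbb R).\tag{4}$$
Indeed, if $|u|\ge U$, the argument has modulus at least $3|u|/2$ unless $|g|>|u|/8$. The left side is then at most $\frac23W(u)+64/u^2\le0.9\,W(u)$. If $|u|<U$, the supremum is at most $1/2$ on the event $|g|\ge4U$, which has fixed positive probability.

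Since $\sqrt t\le\delta$, we have $\sum_{l<I}\sqrt t\,\bar\rho_l\le3C_0\sqrt{It}$. Moving suprema inside expectations can only increase them. So for $I'<I$,
$$\psi_I(x)\le\mathbb E\sup_{|d|\le3C_0\sqrt{It}}\psi_{I'}\big(x+\sqrt{(I-I')t}\,g+d\big).\tag{5}$$

Let $r_*=\lfloor\log_2(1/\delta')\rfloor$. We claim that for $0\le r\le r_*$,
$$\psi_{4^{-r}m}(x)\le\lambda^{r_*-r}\sum_{a=1}^{q-1}W\big(2^r(x-a)\big).$$
For $r=r_*$, apply (5) with $I'=0$ and use $\Pr(|u+g|\le1+3C_0)\le W(u)$. To pass from $r+1$ to $r$, apply (5) with $I'=I/4$, and then (4). At $r=0$ we get $\psi_m(0)\le q\lambda^{r_*}$, which tends to zero with $\delta$. ∎

## 5 Derandomizing a Ladder: The Truncation Method

This section proves Theorem 1.5. Constants depend only on $B,M$.

### 5.1 One Rung

Fix $i<M$ and $y\in E_{i+1}$, and write $f=f_i$, $A=A_i$. Let $\pi(z)\propto\exp(F_i(y+Az)-|z|^2/2)$. Then $f_{i+1}(y)$ is the projection of $\mathbb E_\pi f(y+Az)$ onto $E_{i+1}$. We leave this projection implicit.

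We sample $\pi$ by Hamiltonian Monte Carlo with noise $\omega=(g_0,\dots,g_k)$. Start at $z=g_0$. In round $j=1,\dots,k$, reset the velocity to $g_j$ and follow $\ddot z=-z+A^\top f(y+Az)$ for time $\pi/2$. Within the round,
$$z(u)=z(0)\cos u+g_j\sin u+\int_0^u\sin(u-r)\,A^\top f(y+Az(r))\,dr.$$

Each round preserves $\pi$. Since $\|A\|^2B\le1/4$, two trajectories with the same initial velocity stay within $4/3$ of their initial distance, and end within $1/3$ of it. Integration by parts gives $\mathbb E_\pi|z|^2=O(n)$. Let $H(y,\omega)$ be the final value of $f(y+Az)$. Comparing with a stationary trajectory gives, uniformly in $y$,
$$|f_{i+1}(y)-\mathbb E_\omega H(y,\omega)|=O(\sqrt n\,3^{-k}).\tag{6}$$

Join the rounds into one time interval $[0,s_*]$, and substitute the endpoint of the previous round for $z(0)$. Then $x(s)=y+Az(s)$ solves
$$x(s)=U(s)+\int_0^s\kappa(s,r)\,AA^\top f(x(r))\,dr\tag{7}$$
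with forcing $U(s)=y+A\xi_\omega(s)$. At time $u$ of round $j$ we have $\xi_\omega=g_{j-1}\cos u+g_j\sin u$. The kernel $\kappa$ is nonnegative, with total mass at most $\cos u+(1-\cos u)=1$. Consequently, for any forcing,
$$x(s)=U(s)+Ad\quad\text{for some }d\text{ with }\|d\|_\infty\le\rho_i.\tag{8}$$
If $\omega$ is $2k$-wise Gaussian, then each $\xi_\omega(s)$ is $k$-wise Gaussian.

Let $N$ be a sufficiently large constant times $k^6$. Let $\widetilde\omega=N^{-1/2}\sum_{l=1}^N\widetilde g_l$, where the $\widetilde g_l$ are independent and each is $2k^2$-wise Gaussian.

**Proposition 5.1.** For every $y\in E_{i+1}$,
$$|\mathbb EH(y,\widetilde\omega)-f_{i+1}(y)|=O(n^2k^6)(2^{-k}+\beta_{i+1}(y)).$$

*Proof of Theorem 1.5.* We construct algorithms $\widehat f_i$ with values in $[-B,B]^n$ such that
$$|\widehat f_i(y')-f_i(y)|=O(n^2k^6)(2^{-k}+\beta_i(y))$$
whenever $y,y'\in E_i$ and $\|y-y'\|_\infty\le(M-i)2^{-k}$. For $i=0$ this follows from (L3) and (L1), and it is trivial when $\beta_0(y)\ge1$.

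To generate $\widetilde g_l$, evaluate a random polynomial of degree less than $2k^2$ over $\mathbb F_{2^{20k}}$ at distinct points. Use the values as the first $20k$ bits of uniform variables in $[0,1]$, append independent bits, and apply the Gaussian quantile function. The appended bits are used only in the analysis. Except with probability $2^{-k}$, the polynomials alone determine $\widetilde\omega$ to within $4^{-k}$. Their coefficients form a seed of $O(Nk^3)=O(k^9)$ bits.

To compute $\widehat f_{i+1}(y')$, enumerate the seeds. For each, solve (7) forward in time on a grid of mesh $2^{-k}\pi/2$, holding the force constant between grid points. In place of $A^\top f$ use $A^\top\widehat f_i$, with its coordinates clipped to $[-\rho_i,\rho_i]$. Work with $O(k)$ bits of precision, and return the average of the final values of $\widehat f_i$.

Outside the exceptional event, each call is made within $(M-i)2^{-k}$, in the sup norm, of a point $y+A(\xi_{\widetilde\omega}(s)+d)$ with $\|d\|_\infty\le\rho_i$. By induction and (L2), its expected error is $O(n^2k^6)(2^{-k}+\beta_{i+1}(y))$. Clipping does not increase the error.

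The exact trajectory has expected speed $O(\sqrt n)$, so the grid adds an error $O(\sqrt n\,2^{-k})$. The integral operator in (7) is $1/4$-Lipschitz for the norm $\sup_s\mathbb E|\cdot|$, so these errors are amplified by only a constant factor. Proposition 5.1 completes the induction. Each of the $M$ rungs multiplies the running time by $\exp(O(k^9))$. ∎

### 5.2 Hermite Truncation: Proof of Proposition 5.1

For a smooth map $X$ of a Gaussian vector $g$, let $\Pi X$ be its coordinatewise Hermite truncation to degrees below $k$. Define
$$[\![X]\!]=\sum_{r=1}^k\frac{(4k)^r}{r!}\|D^rX\|,\qquad\epsilon_i=\frac{2^{-i}}{2Bk^2}.$$
For a scalar $Y$ and $1\le r\le k$, (1) shows that the part of degree at least $r$ has $L^2$ norm at most $[\![Y]\!](4\sqrt k)^{-r}$. Together with hypercontractivity, this gives
$$\|Y-\Pi Y\|_2\le2^{-k}[\![Y]\!],\qquad\|\Pi Y-\mathbb EY\|_{2k}\le[\![Y]\!].\tag{9}$$

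By Faà di Bruno's formula, $\nabla^r\langle u,f\circ X\rangle$ is a sum over partitions of $[r]$. A partition with $p$ blocks contributes $\nabla^p\langle u,f\rangle$, acted on by a tensor product of linear maps. The map for a block of size $j$ has norm at most $\|D^jX\|$, and operator norms multiply under tensor products. Hence $[\![f\circ X]\!]\le\sum_{p\ge1}\|D^pf\|[\![X]\!]^p/p!$. By (L1),
$$[\![f_i\circ X]\!]\le2B[\![X]\!]\qquad\text{if }[\![X]\!]\le\epsilon_0.\tag{10}$$

The central estimate says that $f_i$ almost commutes with truncation, even at a pseudorandom point. From now on $\widetilde g$ is any $2k^2$-wise Gaussian vector.

**Lemma 5.2 (Commutation).** If $X$ takes values in $E_i$ and $[\![X]\!]\le\epsilon_i$, then
$$\mathbb E\big|f_i(\Pi X(\widetilde g))-\Pi(f_i\circ X)(\widetilde g)\big|=O(n^2)\big(2^{-k}+\mathbb E\beta_i(X(g))\big).$$

We prove it by induction, together with its consequence for trajectories.

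**Lemma 5.3 (Trajectories).** Assume Lemma 5.2 at rung $i$. Let the forcing $U(s)$ depend on $g$ and on an independent auxiliary random variable. Suppose $[\![U(s)]\!]\le\epsilon_{i+1}$, as a function of $g$, for all $s$ and all auxiliary values. Let $x$ solve (7) with forcing $U$, and let $\widetilde x$ solve it with forcing $\Pi U(\widetilde g)$. Then
$$\mathbb E\big|f(\widetilde x(s_*))-\Pi(f\circ x(s_*))(\widetilde g)\big|=O(n^2)\Big(2^{-k}+\sup_s\mathbb E\beta_i(x(s))\Big),$$
where the expectations include the auxiliary variable.

*Proof of Proposition 5.1.* Replace the summands of $\widetilde\omega$ by true Gaussians one at a time. In one step we compare the noises $a+\widetilde g/\sqrt N$ and $a+g/\sqrt N$, where the auxiliary variable $a$ collects the other summands.

Apply Lemma 5.3 to $U(s)=y+A\xi_{a+g/\sqrt N}(s)$. This is affine in $g$, so $\Pi U=U$ and $[\![U]\!]\le4k/\sqrt N\le\epsilon_{i+1}$. Thus $f(\widetilde x(s_*))=H(y,a+\widetilde g/\sqrt N)$. Truncation preserves the Gaussian mean, and $\widetilde g$ matches low-degree moments, so
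$$\mathbb E\,\Pi(f\circ x(s_*))(\widetilde g)=\mathbb EH(y,a+g/\sqrt N).$$

The noise $a+g/\sqrt N$ is $2k^2$-wise Gaussian. So (8) and (L2) give $\mathbb E\beta_i(x(s))\le\beta_{i+1}(y)$. Each replacement therefore costs $O(n^2)(2^{-k}+\beta_{i+1}(y))$. Sum over the $N$ replacements and use (6). ∎

*Proof of Lemma 5.3.* By (10) and $2B\|A\|^2\le1/2$, every Picard iterate for (7), started from $U$, has $[\![\cdot]\!]\le2\epsilon_{i+1}=\epsilon_i$. The iterates converge uniformly to the smooth solution $x$, and uniform bounds on derivatives pass to the limit. So $[\![x(s)]\!]\le\epsilon_i$.

Since $\Pi$ is linear, we may apply it to (7) and evaluate at $\widetilde g$. With $p(s)=\Pi x(s)(\widetilde g)$ this gives
$$p(s)=\Pi U(s)(\widetilde g)+\int_0^s\kappa(s,r)\,AA^\top\big(f(p(r))+e(r)\big)\,dr,$$
where $e(r)=\Pi(f\circ x(r))(\widetilde g)-f(p(r))$.

Let $e_*=\sup_r\mathbb E|e(r)|$ and $d_*=\sup_s\mathbb E|p(s)-\widetilde x(s)|$. Both are finite because $f$ is bounded. Subtracting the equation for $\widetilde x$ gives $d_*\le d_*/4+e_*/(4B)$. The quantity in the lemma is at most $Bd_*+e_*\le2e_*$, and Lemma 5.2 bounds $e_*$. ∎

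### 5.3 Proof of Lemma 5.2

**The bottom rung.** Both terms on the left have $L^2$ norm at most $B\sqrt n$, so we may assume $\mathbb E\beta_0(X)<1/2$. Let $\bar c=\mathbb EX$. Each coordinate of $X$ is $k^{-3}$-Lipschitz, so $\|X-\bar c\|_\infty\le1/(2B)$ with probability greater than $1/2$. Hence some point $c$ with $\beta_0(c)<1$ lies that close to $\bar c$. So (L3) applies on the cube of radius $1/(2B)$ around $\bar c$.

Fix a coordinate $\phi$ of $f_0$, and let $T$ be its set of at most $k$ relevant coordinates from (L3). Let $P$ be the Taylor polynomial of degree $k-1$, at $\bar c$, of the function $x\mapsto\phi(x_T,\bar c_{T^c})$. For every $x\in\mathbb R^n$,
$$|\phi(x)-P(x)|\le\Gamma(x):=2^{1-k}+2B\sum_u\big(2B(x_u-\bar c_u)\big)^k+\big(Bk\,|x_T-\bar c_T|\big)^k.\tag{11}$$
The first term pays for freezing the coordinates outside $T$ when $x$ is in the cube. The second pays for it when $x$ is outside the cube. The third is the Taylor remainder, bounded by (L1).

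Since $k$ is even, $\Gamma$ is a polynomial of degree $k$. By (9), each coordinate of $\Pi X-\bar c$ has $L^{2k}$ norm at most $\epsilon_0$. So $|(\Pi X-\bar c)_T|$ has $L^{2k}$ norm at most $\sqrt k\,\epsilon_0$, and therefore $\|\Gamma(\Pi X)\|_2=O(n2^{-k})$.

Now consider the polynomial $\Gamma'=P(\Pi X)-\Pi(\phi\circ X)$. Under the Gaussian measure, (9), (10) and (11) give
$$\|\Gamma'\|_2\le\|\Gamma(\Pi X)\|_2+B\big\||\Pi X-X|\big\|_2+\|\phi\circ X-\Pi(\phi\circ X)\|_2=O(n2^{-k}).$$
Both $\Gamma(\Pi X)$ and $\Gamma'$ have degree at most $k^2$, so their second moments are unchanged under $\widetilde g$. By (11), at every point,
$$|\phi(\Pi X)-\Pi(\phi\circ X)|\le\Gamma(\Pi X)+|\Gamma'|.$$
Evaluate at $\widetilde g$, take expectations, and sum over the $n$ coordinates.

**From rung $i$ to rung $i+1$.** Let $[\![X]\!]\le\epsilon_{i+1}$. Apply Lemma 5.3 with $U(s)=X+A\xi_\omega(s)$, where the auxiliary variable $\omega$ is a true Gaussian. By (8) and (L2), $\mathbb E\beta_i(x(s))\le\mathbb E\beta_{i+1}(X)$. We obtain
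$$\mathbb E\big|H(\Pi X(\widetilde g),\omega)-\Pi\big(H(X,\omega)\big)(\widetilde g)\big|=O(n^2)\big(2^{-k}+\mathbb E\beta_{i+1}(X)\big).$$
Move the expectation over $\omega$ inside the norm, and replace $\mathbb E_\omega H$ by $f_{i+1}$ using (6). In the first term this costs $O(\sqrt n\,3^{-k})$. In the second it costs no more, because $\Pi$ contracts the Gaussian $L^2$ norm and $\widetilde g$ preserves the second moment of a truncation. ∎

## 6 Conclusion and Open Problems

On bounded-degree graphs, spectral independence yields deterministic approximate counting in quasi-polynomial time, under the standard conditions of Theorem 1.3. The main remaining question is whether it yields an FPTAS. We have not optimized the exponent $9$, but a logarithmic seed appears to need a different idea.

Our proof needs the spectral gap under every pinning. The recent bounds for colorings with $(1+o(1))\Delta$ colors at girth five [CL26] and $(1+1/e+o(1))\Delta$ colors on general graphs [Yan26] are stated for the unpinned measure, so we do not claim them as applications. Versions that hold under pinnings would give deterministic algorithms at the same thresholds.

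Finally, Theorem 1.8 removes the degree bound by assuming spectral independence under all external fields. We do not know whether pinnings alone suffice for dense systems.

## Appendix A: Derivatives after Smoothing: Proof of Lemma 2.3

The potential of $\pi_y$ has Hessian at least $(1/t_0-B_0)I\succeq I/(2t_0)$. Differentiating the two integral representations of $F$ gives
$$\nabla F=\mathbb E_{\pi_y}\nabla\Phi=\frac{\mathbb E_{\pi_y}x-y}{t_0},\qquad\nabla^2F=\mathbb E_{\pi_y}\nabla^2\Phi+\operatorname{Cov}_{\pi_y}(\nabla\Phi).$$
The Poincaré inequality then gives $\|\nabla^2F\|\le B_0+2t_0B_0^2\le2B_0$.

For the higher derivatives we use the known device of iterating the Poincaré inequality on Appell polynomials. Let $\Lambda(z)=\log\mathbb E_{\pi_y}e^{\langle z,x\rangle}$. The functions $F(y+t_0z)$ and $\Lambda(z)$ differ by a quadratic in $z$. So for $r\ge2$,
$$\nabla^{r+1}F(y)=t_0^{-(r+1)}\nabla^{r+1}\Lambda(0).$$

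For a symmetric $r$-tensor $T$, put
$$P_T(x)=\big\langle T,\nabla_z^re^{\langle z,x\rangle-\Lambda(z)}\big\rangle\big|_{z=0}.$$
For $r\ge1$ we have $\mathbb E_{\pi_y}P_T=0$ and $\partial_jP_T=rP_{T_j}$, where $T_j$ is the $j$th slice of $T$. Hence
$$\|P_T\|_2^2\le2t_0r^2\sum_j\|P_{T_j}\|_2^2,$$
and induction gives $\|P_T\|_2\le(2t_0)^{r/2}r!\,\|T\|_{\rm HS}$.

Differentiate the identity $\langle u,\nabla\Lambda(z)\rangle=\mathbb E_{\pi_y}[\langle u,x\rangle e^{\langle z,x\rangle-\Lambda(z)}]$ a total of $r$ times at zero. This gives
$$\langle\nabla^{r+1}\Lambda(0),u\otimes T\rangle=\operatorname{Cov}_{\pi_y}(\langle u,x\rangle,P_T)\le(2t_0)^{(r+1)/2}r!\,|u|\,\|T\|_{\rm HS}.$$
Therefore $\|D^r\nabla F\|\le(2/t_0)^{(r+1)/2}r!\le(2/t_0)^rr!$. ∎
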